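\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.25cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{{\mathbb T^d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bu}{{\bar u}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}
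\DeclareMathOperator{\Per}{Per}
\allowdisplaybreaks

\begin{document}

\title[Flat flows are varifold solutions]{Flat flows are varifold solutions to Mean Curvature Flow:\\ all dimensions, several phases, volume constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53E10, 49Q20, 49Q15}
\keywords{mean curvature flow, volume-preserving mean curvature flow, multiphase flow, minimizing movements, De Giorgi varifold solutions, Brakke flows}

\begin{abstract}
We prove that the minimizing movements scheme of Almgren--Taylor--Wang and Luckhaus--Sturzenhecker converges unconditionally, along subsequences, to a varifold solution to mean curvature flow. The result holds in every dimension, for any finite number of phases whose surface tensions satisfy the strict triangle inequality, and with exact volume constraints on any of the phases. The limit has quantized multiplicity, transports the phases, and satisfies the sharp energy dissipation inequality. Without constraints it is a Brakke flow. For two phases it is an integral De Giorgi solution, with or without the constraint.
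\end{abstract}

\maketitle

\section{Introduction}

Along a smooth Mean Curvature Flow (MCF), volume preserving or not, area decreases at the rate $\int V^2\dd\Hd$, where $V$ is the normal velocity. The flow is thus formally an $L^2$-gradient flow. Since the associated geodesic distance vanishes \cite{MM}, an implicit time discretization needs a substitute for it. Almgren--Taylor--Wang \cite{ATW} and Luckhaus--Sturzenhecker \cite{LS} proposed
\begin{equation}\label{ATW}
A_k\in\arg\min_A\Big(\Per(A)+\frac1h\int_{A\triangle A_{k-1}}\dist(x,\partial A_{k-1})\dd x\Big).
\end{equation}
The limits as $h\to0$ are called flat flows. They solve MCF in a distributional sense if no perimeter is lost in the limit \cite{LS}, an assumption that holds for mean convex sets \cite{DL}. The corresponding results for volume preserving MCF \cite{MSS,Julin} rest on the same assumption. For partitions, Bellettini and Kholmatov \cite{BK} constructed flat flows and identified them in situations where the bounded phases lie apart from each other.

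Two recent works remove the assumption on the perimeters. Laux and Poiatti \cite{LP} replace the distance term in \eqref{ATW} by a nonlocal one that contains a second parameter $\alpha$. For $d=2,3$, letting first $h\to0$ and then $\alpha\to0$, they obtain De Giorgi varifold solutions in the sense of \cite{HL} to two-phase MCF and volume preserving MCF. They leave open the higher dimensions, the integrality of the limit, and the multiphase case. De Gennaro and Stuvard \cite{DS} then proved that \eqref{ATW} itself converges to an integral Brakke flow which transports the sets, for two phases, without constraint, and for $d\le7$. Their proof uses a pointwise curvature bound, which comes from the stable Bernstein theorem, and the calibration of Chambolle \cite{Cha}, which is a two-phase tool. Weak solutions have also been constructed by other methods: see \cite{KT,ST,LT} for multiphase flows with equal surface tensions and \cite{Tak} for two-phase volume preserving MCF.

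In the present work we prove unconditional convergence in every dimension, for any number of phases, for unequal surface tensions, and with exact volume constraints (Theorem \ref{main}). For two phases our scheme is \eqref{ATW}. In particular, the conclusion of the main theorem of \cite{LP} holds for all $d\geq2$, with integral varifolds, for the classical one-parameter scheme (Corollary \ref{DG}). In the constrained case we obtain the sharp global energy inequality, but not Brakke's localized one; see Remark \ref{limits}.

The difficulty is that comparing $A_k$ with $A_{k-1}$ yields only half of the dissipation. We recover the full amount as follows. Rectifiability of the limit forces two consecutive steps to be single flat graphs at scale $\sqrt h$, outside a set of vanishing area. We build an intermediate partition, equal to the old step near this exceptional set and to the new step away from it. Minimality compares the new step with the intermediate one, and convexity of the area integrand compares the intermediate one with the old step. The two regimes are joined across a layer much wider than $\sqrt h$, at negligible cost. Junctions and other singularities lie in the exceptional set and never need to be analyzed.

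\section{Main results}

Let $d\ge2$, $\T=\R^d/\mathbb Z^d$, and $S=\{1,\dots,N\}$ with $N\geq 2$. The surface tensions $\sigma_{ij}=\sigma(i,j)$ satisfy $\sigma_{ii}=0$, $\sigma_{ij}=\sigma_{ji}>0$ for $i\ne j$, and
\begin{equation}\label{tri}
\sigma_{ij}<\sigma_{il}+\sigma_{lj}\qquad\text{for distinct }i,j,l.
\end{equation}
This is automatic for two phases and for equal tensions. We denote by $G$ the discrete set of all nonempty finite sums of the numbers $\sigma_{ij}$, $i\neq j$, repetitions allowed.

A \emph{partition} is a map $u\in BV(\T;S)$. It has phase indicators $\chi_i=\one_{\{u=i\}}$, a jump set $J_u$, traces $u^\pm$, and a unit normal $\nu$ pointing towards $u^+$. We set
\[
\mu_u:=\sigma(u^+,u^-)\,\Hd\llcorner J_u,\qquad E[u]:=\mu_u(\T),\qquad \Sigma_u:=\spt\mu_u,\qquad \rho_u:=\dist(\cdot,\Sigma_u).
\]
By the triangle inequality, $u\mapsto\mu_u(O)$ is lower semicontinuous in $L^1$ for every open set $O$. The distance term is $D(u,\bu):=\int_\T f_\bu(x,u(x))\dd x$, where we allow either of the choices
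\begin{align}
f_\bu(x,i)&:=\sigma(i,\bu(x))\,\rho_\bu(x),\tag{A}\label{A}\\
f_\bu(x,i)&:=\tfrac12\big(\dist(x,\spt\bar\chi_i)+\one_{\{\bu\ne i\}}(x)\rho_\bu(x)\big)\qquad\text{if }\sigma_{jl}=1\text{ for all }j\neq l.\tag{B}\label{B}
\end{align}
Here the distance to the empty set is taken to be $\sqrt d$. Choice \eqref{B} is one half of the sum over the phases of the distance terms in \eqref{ATW}, and gives the scheme of \cite{BK}. For $N=2$ and $\sigma_{12}=1$ both choices give \eqref{ATW}. The functions $f_\bu(\cdot,i)$ are bounded and Lipschitz, uniformly in $\bu$, with constant $1$ in case \eqref{B}. Moreover, almost everywhere,
\begin{equation}\label{fprop}
f_\bu(x,\bu(x))=0,\qquad f_\bu(x,i)\ge c\rho_\bu(x)\quad\text{for }i\ne\bu(x).
\end{equation}

Fix an initial partition $u_0$ and a possibly empty set $I\subset S$ of constrained phases. We assume that $m_i:=|\{u_0=i\}|>0$ for $i\in I$ and that $\sum_{i\in I}m_i<1$; to prescribe all volumes, one omits one phase from $I$. Let $\M$ be the set of partitions with $|\{u=i\}|=m_i$ for all $i\in I$.

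\begin{definition}[Discrete flows]\label{discrete}
Partitions $u_0^h\in\M$ are \emph{well prepared} if, as $h\to0$,
\[
u_0^h\to u_0\text{ in }L^1,\qquad E[u_0^h]\to E[u_0],\qquad |\{\rho_{u_0^h}<\sqrt h\}|\to0 .
\]
A \emph{discrete flow} starting from $u_0^h$ is any sequence
\[
u_k^h\in\arg\min_{u\in\M}\Big(E[u]+\frac1hD(u,u_{k-1}^h)\Big),\qquad k\ge1.
\]
For $t\in[(k-1)h,kh)$ we set $u^h(t):=u_k^h$ and $\mu_t^h:=\mu_{u_k^h}$.
\end{definition}

Minimizers exist by the direct method. If $|\Sigma_{u_0}|=0$, then $u_0^h=u_0$ is well prepared. Some preparation is needed in general, since $D(\cdot,u_0)\equiv0$ in case \eqref{A} when $\Sigma_{u_0}=\T$.

\begin{definition}[Varifold solutions]\label{sol}
Let $(u(t))_{t\geq0}$ be partitions in $\M$, let $(\mu_t)_{t\ge0}$ be a weakly* measurable family of Radon measures on $\T$, and put $\mu:=\mu_t\dd t$. The couple is a \emph{varifold solution} with initial datum $u_0$ if the following holds for all $0\le s<t\le T<\infty$.
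\begin{enumerate}
\item \emph{(Compatibility).} We have $u\in C^{1/2}([0,\infty);L^1)$, $u(0)=u_0$, $\mu_0=\mu_{u_0}$, and $\mu_{u(t)}\le\mu_t$. We write $\nabla\chi_i(t)=q_i\,\mu_t$.
\item \emph{(Quantization).} For almost every $\tau$, $\mu_\tau$ is the weight of a rectifiable $(d-1)$-varifold with multiplicity in $G$ and generalized mean curvature vector $H$, and $H\in L^2(\T\times(0,T);\mu)$.
\item \emph{(Motion law).} There are $\lambda_i\in L^2_{loc}([0,\infty))$, $i\in I$, such that the velocity
\begin{equation}\label{law}
v:=H-\sum_{i\in I}\lambda_iq_i
\end{equation}
is $\mu$-a.e.\ normal to the varifold and, for all $i\in S$ and $\phi\in C^1(\T\times[0,T])$,
\begin{equation}\label{transport}
\int_\T\chi_i\phi\dd x\Big|_s^t=\int_s^t\!\!\int_\T\chi_i\,\partial_\tau\phi\dd x\dd\tau-\int_s^t\!\!\int_\T\phi\,v\cdot q_i\dd\mu .
\end{equation}
\item \emph{($L^2$-flow, cf.\ \cite{MR}).} For all $\phi\in C_c^1(\T\times(0,T))$,
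\begin{equation}\label{L2flow}
\Big|\int(\partial_\tau\phi+\nabla\phi\cdot v)\dd\mu\Big|\le C_T\|\phi\|_\infty .
\end{equation}
\item \emph{(Sharp energy dissipation inequality).}
\begin{equation}\label{EDI}
\mu_t(\T)+\int_s^t\!\!\int_\T|v|^2\dd\mu\le\mu_s(\T).
\end{equation}
\end{enumerate}
\end{definition}

\begin{theorem}[Unconditional convergence]\label{main}
Let $d\ge2$, $N\ge2$, let $\sigma$ satisfy \eqref{tri}, and let $u_0$ and $I$ be as above. Then well-prepared data exist. For any such data and any discrete flows, every sequence $h\to0$ has a subsequence along which
\[
u^h(t)\to u(t)\ \text{ in }L^1,\qquad\mu_t^h\overset*\rightharpoonup\mu_t\qquad\text{for every }t\ge0 .
\]
Every such limit is a varifold solution with initial datum $u_0$. If $I=\emptyset$, it is also a Brakke flow \cite{Bra}: for all $0\le s<t$ and all nonnegative $\phi\in C^1(\T\times[0,t])$,
\begin{equation}\label{Brakke}
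\mu_t(\phi(\cdot,t))-\mu_s(\phi(\cdot,s))\le\int_s^t\!\!\int_\T\big(\partial_\tau\phi+\nabla\phi\cdot H-\phi|H|^2\big)\dd\mu .
\end{equation}
\end{theorem}

\begin{corollary}[De Giorgi solutions]\label{DG}
Let $d\geq 2$, $N=2$, $\sigma_{12}=1$, and let $I=\emptyset$ or $I=\{1\}$. Then every limit in Theorem \ref{main} defines a De Giorgi varifold solution to MCF, respectively to volume preserving MCF, in the sense of \cite[Definition 2.2]{LP}. Its varifolds are integral for almost every time.
\end{corollary}

The definition of \cite{LP} is recalled in Section \ref{secDG}.

\begin{remark}[The Euclidean case]
For a bounded initial set in $\R^d$, the iterates of \eqref{ATW} remain in a fixed ball. By \eqref{Linf} below, for small $h$ they are also minimizers on a large torus. After rescaling, Theorem \ref{main} thus extends the Brakke and transport properties proved in \cite{DS} to all dimensions.
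\end{remark}

\begin{remark}[What is not proved]\label{limits}
We do not claim that $\mu_t=\mu_{u(t)}$. For $I\ne\emptyset$ we do not obtain the analogue of \eqref{Brakke}, in which $\nabla\phi\cdot H-\phi|H|^2$ is replaced by $(\nabla\phi-\phi H)\cdot v$. Its discrete version contains products of the Lagrange multipliers with localized rates of change of volume, and we only know that these factors converge weakly in time. For $\phi=1$ the rates vanish, which is why \eqref{EDI} survives.
\end{remark}

\section{Proof of Theorem \ref{main}}

Let $E_*:=\sup_hE[u_0^h]$ along the given sequence, and let $h$ be small. Constants $c,C>0$ depend only on $d$, $\sigma$, $E_*$ and the $m_i$. We drop the index $h$ from the iterates. When a step $k\geq1$ is fixed we write
\[
u=u_k,\quad\bu=u_{k-1},\quad f=f_\bu,\quad\rho=\rho_\bu,\quad D(w)=D(w,\bu),\quad\F=E+\tfrac1hD .
\]
We also set $D_k:=D(u_k,u_{k-1})$ and $a_k:=1+\sqrt{D_k}/h$. Minimality gives $\F[u]\le E[\bu]\le E_*$, and hence
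\begin{equation}\label{basic}
\sum_{k\geq1}D_k\le E_*h,\qquad\sum_{1\le k\le T/h+1}ha_k^2\le C(1+T).
\end{equation}

\subsection{Removal of the volume constraints}
For a partition $w$ let $\delta(w):=\sum_{i\in I}\big||\{w=i\}|-m_i\big|$. Then $\delta(w)\le2|\{w\ne u\}|$, and $\delta\equiv0$ if $I=\emptyset$. We use Almgren's volume-fixing variations, cf.\ \cite[Chapter 29]{Maggi}. The point is to estimate their effect on $D$ without any regularity of $\bu$.

\begin{lemma}\label{fix}
There is $\delta_0>0$ with the following property. If $E[w]\le E_*$ and $\delta(w)\le\delta_0$, then there are smooth fields $\xi_j$, $j\in I$, with $\|\xi_j\|_{C^1}\le C$, such that the matrix $(\int_{\{w=i\}}\Div\xi_j)_{i,j\in I}$ has an inverse of norm at most $2$. There is also a diffeomorphism $\Psi$ with $\|\Psi-\mathrm{id}\|_{C^1}\le C\delta(w)$ and $w\circ\Psi^{-1}\in\M$. Moreover, for every partition $w$,
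\begin{align}
\F[u]&\le\F[w]+C\delta(w)\Big(1+\frac{\delta(w)+\sqrt{D(w)}}h\Big),\label{pen1}\\
\F[u]&\le\F[w]+Ch^{-1/2}|\{w\ne u\}|.\label{pen2}
\end{align}
\end{lemma}

\begin{proof}
For an element of $\M$, the functions $1$ and $\chi_i$, $i\in I$, are linearly independent. Hence there are smooth fields with $\int\chi_i\Div\xi_j=\delta_{ij}$. The set $\M\cap\{E\le E_*\}$ is compact in $L^1$, and by $BV$ compactness $w$ is close to it if $\delta_0$ is small. So finitely many families $(\xi_j)$ suffice for the first claim. The constrained volumes of the image of $w$ under $\mathrm{id}+\sum s_j\xi_j$ are polynomials in $s$ with bounded coefficients, and the inverse function theorem yields $\Psi$.

For \eqref{pen1} we may assume that $\F[w]\le\F[u]\le E_*$ and $0<\delta:=\delta(w)\le\delta_0$, since otherwise the claim is trivial. The partition $w':=w\circ\Psi^{-1}$ satisfies $E[w']\le E[w]+C\delta$ and $|\{w'\ne w\}|\le C\delta$. Let $\ell:=C'\delta+\sqrt{D(w)}$, with $C'$ so large that $|f(\Psi(x),i)-f(x,i)|\le\ell/2$. Split $f=\min\{f,\ell\}+f^\ell$, where $f^\ell:=(f-\ell)_+$. Passing from $w$ to $w'$ changes the integral of the first part by at most $C\delta\ell$. For the second part,
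\[
f^\ell(\Psi(x),w(x))\le f^\ell(x,w(x))+C\delta\,\one_{\{f(x,w(x))>\ell/2\}} .
\]
A change of variables, Chebyshev's inequality and the bound $D(w)\le C$ give
\[
D(w')\le D(w)+C\delta\big(\ell+D(w)+D(w)/\ell\big)\le D(w)+C\delta\big(\delta+\sqrt{D(w)}\big).
\]
Since $\F[u]\le\F[w']$, this proves \eqref{pen1}. For \eqref{pen2} we may again assume $\F[w]\le E_*$, so that $D(w)\le E_*h$. If $\delta(w)\le\sqrt h$ we apply \eqref{pen1}. Otherwise $\F[u]\le E_*\le E_*h^{-1/2}\delta(w)$.
\end{proof}

\subsection{Estimates for a single step}
We call a partition $u$ \emph{almost minimizing at scale} $R<1/2$ if
\begin{equation}\label{am}
\mu_u(B)\le\mu_w(B)+R^{-1}|\{w\ne u\}|
\end{equation}
whenever $B$ is a ball of radius at most $R$ and $\{w\ne u\}\Subset B$. The next lemma is an elimination property of the type found by White \cite{White} and Leonardi \cite{Leo}. We include a proof.

\begin{lemma}\label{elim}
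There is $c_0=c_0(d,\sigma)>0$ with the following property. Let $\emptyset\ne K\subset S$, where $\#K\le2$ unless all tensions are equal. If $u$ is almost minimizing at scale $R\geq r$ and $|\{u\notin K\}\cap B_r(x)|\le c_0r^d$, then $u\in K$ a.e.\ in $B_{r/2}(x)$. It is enough that \eqref{am} holds for the competitors that replace, in a ball $B_s(x)$ with $s<r$, the labels outside $K$ by labels in $K$.
\end{lemma}

\begin{proof}
There is a random map $\pi\colon S\to K$, equal to the identity on $K$, such that the mean of $\sigma(\pi i,\pi j)$ is at most $\sigma_{ij}-c$ whenever $i\ne j$ and $\{i,j\}\not\subset K$. This is clear if $\#K=1$. For equal tensions, choose the values $\pi i$, $i\notin K$, independently and uniformly in $K$. For $K=\{1,2\}$ put $\tau_i:=\frac12(\sigma_{12}+\sigma_{1i}-\sigma_{2i})\in[0,\sigma_{12}]$. Choose $\tau$ uniformly in $(0,\sigma_{12})$, and let $\pi i=1$ if $\tau_i<\tau$ and $\pi i=2$ otherwise. The mean is then
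\[
|\tau_i-\tau_j|\le\tfrac12|\sigma_{1i}-\sigma_{1j}|+\tfrac12|\sigma_{2i}-\sigma_{2j}|<\sigma_{ij},
\]
by \eqref{tri}, because one of the labels $1,2$ lies outside $\{i,j\}$.

Let $m(s):=|\{u\notin K\}\cap B_s(x)|$. Replace $u$ by $\pi\circ u$ in $B_s(x)$ and average \eqref{am} over $\pi$. For a.e.\ $s<r$ this gives $c\Per(\{u\notin K\};B_s(x))\le Cm'(s)+m(s)/R$. By the isoperimetric inequality, $c\,m^{1-1/d}\le Cm'+m/R$. Since $m^{1/d}/R\le c_0^{1/d}$, the last term can be absorbed if $c_0$ is small. Thus $m(r/2)>0$ implies $m(r)\ge cr^d$, with $c$ independent of $c_0$. This is impossible for $c_0<c$.
\end{proof}

If $u$ is almost minimizing at scale $R$ and $r\le R$, then
\begin{equation}\label{dens}
\mu_u(B_r(x))\le Cr^{d-1}\quad\text{for }x\in\T,\qquad\mu_u(B_r(x))\ge cr^{d-1}\quad\text{for }x\in\Sigma_u .
\end{equation}
The upper bound follows by comparison with a constant. The lower bound follows from the relative isoperimetric inequality and Lemma \ref{elim}, with $K$ consisting of the label of largest volume in the ball. In particular $|\Sigma_u|=0$.

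We define the discrete velocity on $J_u$ by
\begin{equation}\label{vk}
v_k:=\frac{f(x,u^-)-f(x,u^+)}{h\,\sigma(u^+,u^-)}\,\nu .
\end{equation}
The following bounds are those of \cite{LS}, extended to our setting.

\begin{proposition}\label{step}
There is $c_1\in(0,1)$ such that every $u=u_k$, $k\ge1$, is almost minimizing at scale $R:=c_1\sqrt h$, and
\begin{equation}\label{Linf}
f(x,u(x))\le C\sqrt h\ \text{ a.e.},\qquad\text{hence}\qquad\rho\le CR\ \text{ a.e.\ on }\{u\ne\bu\}.
\end{equation}
The varifold with weight $\mu_u$ has a generalized mean curvature $H_k$, and there are $\lambda_{k,i}\in\R$ with
\begin{gather}
v_k\,\mu_u=H_k\,\mu_u-\sum_{i\in I}\lambda_{k,i}\nabla\chi_i,\label{EL}\\
\|v_k\|_{L^2(\mu_u)}+\|H_k\|_{L^2(\mu_u)}+|\lambda_k|\le Ca_k .\label{L2}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: proof of \eqref{Linf}.} Let $M$ be the essential supremum of $f(x,u(x))$. By continuity there are labels $i,l$ and a point $x_0\in\spt\chi_i$ with $f(x_0,i)=M$ and $f(x_0,l)=0$. We may assume that $M/\sqrt h$ is large. In case \eqref{A} we have $\bu=l$ on $B_{\sqrt h}(x_0)$, and we set $K:=\{l\}$. In case \eqref{B} we set $K:=\{j\ne i: f(x_0,j)\le M+\sqrt h\}$. This set contains $l$ and every label other than $i$ that $u$ takes in $B_{\sqrt h}(x_0)$.

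In both cases, on $\{u\notin K\}\cap B_{\sqrt h}(x_0)$ we have $f(x,u(x))\ge cM$, and changing the label to one in $K$ raises $f$ by at most $3\sqrt h$. By \eqref{pen2}, Lemma \ref{elim} applies with $r=c\sqrt h$. Since $i\notin K$, it gives $|\{u\notin K\}\cap B_r(x_0)|>c_0r^d$. Now use \eqref{pen2} with $w=l$ in $B_r(x_0)$, where $f(\cdot,l)\le Cr$, and $w=u$ elsewhere. We obtain
\[
ch^{-1}Mr^d\le Cr^{d-1}+Ch^{-1}r^{d+1}+Ch^{-1/2}r^d,
\]
that is, $M\le C\sqrt h$.

\emph{Step 2: almost minimality.} Let $B$ be a ball of radius at most $\sqrt h$ on which $u$ is not constant; otherwise \eqref{am} is trivial. By Step 1, $f(\cdot,i)\le C\sqrt h$ on $B$ for each label $i$ that $u$ takes in $B$. In case \eqref{A}, the inequality $\sigma_{ij}\rho\le f(\cdot,i)+f(\cdot,j)$ extends this bound to all labels. In case \eqref{B}, we may replace in any competitor all other labels in $B$ by one label that $u$ takes in $B$. This increases neither its energy nor the set where it differs from $u$. In both cases \eqref{pen2} gives \eqref{am}.

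\emph{Step 3: the bound on $v_k$.} For $x\in J_u$ let $F(x):=\max\{f(x,u^+),f(x,u^-)\}$, so that $ch|v_k|\le F\le C\sqrt h$. There is a small $c_2>0$ such that, for $0<s\le c_2F(x)$, we have $s\le R/2$ and
\[
\big|\{y\in B_s(x): cF(x)\le f(y,u(y))\le CF(x)\}\big|\ge c_0s^d .
\]
In case \eqref{A}, $F(x)$ is comparable to $\rho(x)$ and $\bu$ equals a constant $l$ on $B_{\rho(x)}(x)$; we apply Lemma \ref{elim} with $K=\{l\}$. In case \eqref{B} we apply it with $K=S\setminus\{i\}$, where $i\in\{u^+,u^-\}$ attains the maximum.

For $n\in\mathbb Z$ take a maximal $2s$-separated subset of $J_n:=\{2^{-n}<F\le2^{1-n}\}$, with $s=c_22^{-n}$. The last display and the upper bound in \eqref{dens} give
\[
\int_{J_n}F^2\dd\mu_u\le C\int_{\{c2^{-n}\le f(y,u(y))\le C2^{-n}\}}f(y,u(y))\dd y .
\]
Summing over $n$, we find $h^2\int|v_k|^2\dd\mu_u\le CD_k$.

\emph{Step 4: the Euler--Lagrange equation.} Let $P_k:=\Id-\nu\otimes\nu$. Apply the multiplier rule to the deformations $\mathrm{id}+\tau\xi+\sum s_j\xi_j$, with $\xi_j$ from Lemma \ref{fix}. This yields numbers $\lambda_{k,i}$ such that
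\begin{equation}\label{weakEL}
\int\big(P_k:\nabla\xi+v_k\cdot\xi\big)\dd\mu_u=\sum_{i\in I}\lambda_{k,i}\int\chi_i\Div\xi\dd x\qquad\text{for all }\xi\in C^1(\T;\R^d).
\end{equation}
This is \eqref{EL}, since $|\nabla\chi_i|\le C\mu_u$. The choice $\xi=\xi_j$ gives $|\lambda_k|\le Ca_k$, and \eqref{L2} follows.
\end{proof}

From now on $R=c_1\sqrt h$. For $k\ge2$ the partition $\bu$ also satisfies \eqref{dens}. Let $W^s$ denote the open $s$-neighborhood of a Borel set $W$. For $0<\ell\le R$,
\begin{equation}\label{tube}
|W\cap\{u\ne\bu\}|\le C\ell\,\mu_\bu(W^{2\ell})+CD_k/\ell .
\end{equation}
Indeed, the part where $\rho\ge\ell$ is controlled by \eqref{fprop}. The part where $\rho<\ell$ is covered by the balls of radius $3\ell$ centered in a maximal $2\ell$-separated subset of $\Sigma_\bu\cap W^\ell$, whose number is bounded by \eqref{dens}. Taking $W=\T$ and $\ell=c\sqrt{D_k}$ gives
\begin{equation}\label{L1}
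|\{u_k\ne u_{k-1}\}|\le C\sqrt{D_k}\le Cha_k\qquad(k\ge2).
\end{equation}

We next localize the minimality of $u$. Set $\iota:=0$ if $I=\emptyset$ and $\iota:=1$ otherwise.

\begin{lemma}\label{paste}
Let $k\ge2$, and let $w$ be a partition with $w(x)\in\{u(x),\bu(x)\}$ a.e. For $0\le\phi\in C^1(\T)$,
\[
\mu_u(\phi)\le\mu_w(\phi)+C\int_{\{w\ne u\}}\big(|\nabla\phi|+\iota a_k\phi\big)\dd x .
\]
\end{lemma}

\begin{proof}
Let $w_s$ equal $w$ on $\{\phi>s\}$ and $u$ elsewhere. Then $D(w_s)\le D_k$ by \eqref{fprop}, and $\delta(w_s)\le C\sqrt{D_k}$ by \eqref{L1}. So \eqref{pen1} gives $E[u]\le E[w_s]+C\iota a_k|\{w_s\ne u\}|$. For a.e.\ $s>0$ the pasting formula \cite[Theorem 3.84]{AFP} turns this into
\[
\mu_u(\{\phi>s\})\le\mu_w(\{\phi>s\})+\int_{\{\phi=s\}}\sigma(u,w)\dd\Hd+C\iota a_k|\{w\ne u\}\cap\{\phi>s\}| .
\]
Integrate in $s$ and use the coarea formula.
\end{proof}

\subsection{Compactness as $h\to0$}

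\subsubsection{Initial data}
If $u_0$ is given, let $w_\eta$ minimize $E[w]+\eta^{-1}|\{w\ne u_0\}|$ among all partitions. Then $w_\eta\to u_0$ and $E[w_\eta]\to E[u_0]$ as $\eta\to0$. Since $w_\eta$ is almost minimizing at scale $\eta$, the closed set $\Sigma_{w_\eta}$ is Lebesgue null. The diffeomorphism of Lemma \ref{fix} moves $w_\eta$ into $\M$ and preserves these properties. Letting $\eta=\eta(h)\to0$ slowly enough, we obtain well-prepared data.

For any well-prepared data, \eqref{fprop} and \eqref{basic} give
\[
|\{u_1^h\ne u_0^h\}|\le|\{\rho_{u_0^h}<\sqrt h\}|+C\sqrt h\to0 .
\]

\subsubsection{Phases and measures}
By \eqref{L1} and \eqref{basic}, $|\{u^h(t)\ne u^h(s)\}|\le C\sqrt{|t-s|+h}$. Together with $BV$ compactness, this gives a subsequence with $u^h(t)\to u(t)\in\M$ for every $t$, where $u\in C^{1/2}([0,\infty);L^1)$ and $u(0)=u_0$.

Lemma \ref{paste} with $w=\bu$ shows that $\mu_{u_k}(\phi)-\mu_{u_{k-1}}(\phi)\le C\|\phi\|_{C^1}ha_k^2$ for $\phi\ge0$ and $k\geq2$. By \eqref{basic}, the functions $t\mapsto\mu_t^h(\phi)$ are locally bounded in $BV$. Helly's theorem, applied to countably many $\phi$, gives a further subsequence with $\mu_t^h\overset*\rightharpoonup\mu_t$ for every $t$. Lower semicontinuity gives $\mu_{u(t)}\le\mu_t$, and $\mu_0=\mu_{u_0}$ because $\mu_0(\T)\le E[u_0]$. This proves property (1).

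Now fix any sequence along which these convergences hold. Let $v^h,\lambda^h,a^h,P^h$ be equal to $v_k,\lambda_k,a_k,P_k$ on $[(k-1)h,kh)$, and let $\mu^h:=\mu^h_t\dd t$. Then $\mu^h\overset*\rightharpoonup\mu$. By \eqref{L2}, \eqref{basic} and the compactness of measure-function pairs \cite[Theorem 4.4.2]{Hut}, along a subsequence
\begin{equation}\label{weakconv}
v^h\mu^h\overset*\rightharpoonup v\mu,\qquad\lambda^h\rightharpoonup\lambda\ \text{ in }L^2(0,T),\qquad v\in L^2(\T\times(0,T);\mu),
\end{equation}
for every $T$. Below, constants $C_T$ may also depend on $T$.

\subsubsection{Limit varifolds}
By Fatou's lemma, $\liminf_ha^h(t)<\infty$ for a.e.\ $t$. For such $t$, \eqref{L2} and Lemma \ref{quant} show that $\mu_t$ is the weight of a rectifiable varifold with multiplicity in $G$. Let $P(x,t)$ be the projection onto its tangent plane; it is $\mu$-measurable, being obtained by blow-up. We claim that, for every continuous $\psi$,
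\begin{equation}\label{var}
\int_0^T\!\!\int_\T\psi(x,t,P^h)\dd\mu^h\to\int_0^T\!\!\int_\T\psi(x,t,P)\dd\mu .
\end{equation}
We use a truncation in time, cf.\ \cite{MR}. Fix $M$ and $t$. Along any subsequence with $a^h(t)\le M$, every varifold limit at time $t$ is rectifiable with weight $\mu_t$, and is therefore uniquely determined. Hence the difference of the two inner integrals, multiplied by $\one_{\{a^h(t)\le M\}}$, tends to zero. Since $|\{a^h>M\}\cap(0,T)|\le C_T/M^2$, dominated convergence proves \eqref{var}.

We can now pass to the limit in \eqref{weakEL}, multiplied by a test function in time. For a.e.\ $t$ we find that the limit varifold has mean curvature $H=v+\sum_{i\in I}\lambda_iq_i$. Since $|q_i|\le C$, this proves property (2) and \eqref{law}.

Finally, $P^hv^h=0$. For continuous fields $\bar P$ and $\xi$, we deduce from \eqref{weakconv} and \eqref{var} that
\[
\Big|\int_0^T\!\!\int_\T\bar Pv\cdot\xi\dd\mu\Big|\le C_T\|\xi\|_\infty\|\bar P-P\|_{L^2(\T\times(0,T);\mu)} .
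\]
Letting $\bar P\to P$ gives $Pv=0$, so $v$ is normal.

\subsection{Flatness at most points}
Let $k\ge2$ and $r:=r_0R$, where $r_0$ is fixed in Lemma \ref{flat}. We write $B'_r$ for balls in $\R^{d-1}$.

\begin{definition}
A point $x\in\Sigma_u\cup\Sigma_\bu$ is \emph{$\eps$-regular} if there are labels $i\ne j$, orthonormal coordinates $(y',y_d)$ centered at $x$, and functions $\gamma\in C^2(B_r')$, $\bar\gamma\in C^1(B'_r)$ with
\[
r^{-1}(|\gamma|+|\bar\gamma|)+|\nabla\gamma|+|\nabla\bar\gamma|+r|\nabla^2\gamma|\le\eps,
\]
such that, a.e.\ in $B_r(x)$, $u$ equals $i$ below the graph of $\gamma$ and $j$ above it, and $\bu$ equals $i$ below the graph of $\bar\gamma$ and $j$ above it.
\end{definition}

\begin{lemma}\label{flat}
There is $r_0=r_0(d,\sigma)\in(0,1)$ such that for every $\eps>0$ there is $\kappa>0$, independent of $h$ and $k$, with the following property. If $x\in\Sigma_u\cup\Sigma_\bu$, $|e|=1$, and
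\[
\int_{B_R(x)}|\nu\otimes\nu-e\otimes e|^2\dd\mu_u+R^{-1}|\{u\ne\bu\}\cap B_R(x)|\le\kappa R^{d-1},
\]
then $x$ is $\eps$-regular.
\end{lemma}

\begin{proof}
Consider a sequence of such configurations with $\kappa\to0$. Translate, rotate and rescale so that $x=0$, $e=e_d$ and $R=1$, and call the resulting partitions $u^n,\bu^n$. By \eqref{dens}, along a subsequence both converge in $L^1(B_1)$ to the same $u^\infty$. This limit satisfies \eqref{am} in $B_1$: paste a competitor into $u^n$ along a sphere on which $u^n\to u^\infty$ in $L^1$, and use lower semicontinuity.

The horizontal components of $\nu$ tend to zero in $L^2(\mu_{u^n})$. Hence $u^\infty$ is a step function of $y_d$ with locally finitely many jumps. It jumps at $0$, since otherwise Lemma \ref{elim} would make both $u^n$ and $\bu^n$ constant near $0$.

Suppose that the next jump is at height $s\in(0,1/4)$. Let $l$ be the value on $(0,s)$, and let $i$ and $j$ be the values just below and just above this interval. Replacing $l$ by $i$ in $B'_{1/2}\times(0,s)$, we get from \eqref{am} that $\sigma_{il}+\sigma_{lj}-\sigma_{ij}\le Cs$. The left-hand side is positive by \eqref{tri}, also when $i=j$. The same argument applies below $0$. So there is $r_0=r_0(d,\sigma)$ such that $u^\infty$ has no other jump in $B_{8r_0}$.

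By Lemma \ref{elim} with $\#K=2$, for large $n$ the partitions $u^n$ and $\bu^n$ take only the two values of $u^\infty$ in $B_{4r_0}$. There, each of these phases is a $\Lambda$-minimizer of perimeter, with $\Lambda\le C$, and converges in $L^1$ to a half-space. By the small-excess regularity theorem \cite[Theorems 26.3 and 26.6]{Maggi}, the boundaries of such sets converge locally as $C^{1,\alpha}$ graphs, for $\alpha<1/2$ and in every dimension. We obtain functions $\gamma_n,\bar\gamma_n\to0$ in $C^{1,\alpha}(B'_{2r_0})$.

By \eqref{vk} and \eqref{EL}, the scalar mean curvature of the graph of $\gamma_n$ is the restriction of a function with Lipschitz constant at most $CR^2/h\le C$. It is bounded by $C$, thanks to \eqref{Linf} and $|\lambda_k|\le C/\sqrt h$. Schauder estimates bound $\gamma_n$ in $C^{2,\alpha}(B'_{3r_0/2})$, so $\gamma_n\to0$ in $C^2(B'_{r_0})$. Hence the origin is $\eps$-regular for large $n$, and the lemma follows by contradiction.
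\end{proof}

Fix a small $\eps>0$. Let $Z_k$ be the set of points of $\Sigma_u\cup\Sigma_\bu$ that are not $\eps$-regular, and define
\begin{gather*}
\zeta_k:=\min\Big\{1,\Big(\frac\eps R\dist(\cdot,Z_k)-1\Big)_+\Big\},\qquad U_k:=\Big\{\dist(\cdot,Z_k)<\frac{3R}\eps\Big\},\\
\beta_k:=|U_k\cap\{u\ne\bu\}| .
\end{gather*}
Here $\dist(\cdot,Z_k)=\infty$ if $Z_k=\emptyset$. Note that $\zeta_k=1$ outside $U_k$ and $|\nabla\zeta_k|\le\eps/R$.

\begin{lemma}\label{few}
For fixed $\eps$ and $T$,
\[
\lim_{h\to0}\sum_{2\le k\le T/h+1}\big(h\,\mu_{u_k}(U_k)+\beta_k\big)=0 .
\]
\end{lemma}

\begin{proof}
Let $\bar P$ be a continuous matrix field on $\T\times[0,T+1]$ with modulus of continuity $\omega$. Take a maximal $2R$-separated subset of $Z_k$, and let $n_k$ be its cardinality. For a point $x$ of this subset and $t\in[(k-1)h,kh)$, choose $e$ such that $\Id-e\otimes e$ is as close as possible to $\bar P(x,t)$. Then on $B_R(x)$
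\[
|\nu\otimes\nu-e\otimes e|\le2|P_k-\bar P(x,t)|\le 2|P_k-\bar P(\cdot,t)|+2\omega(R).
\]
The hypothesis of Lemma \ref{flat} fails at $x$. Summing over the disjoint balls, we get
\[
\kappa R^{d-1}n_k\le C\int|P_k-\bar P(\cdot,t)|^2\dd\mu_{u_k}+C\omega(R)^2+R^{-1}|\{u_k\ne u_{k-1}\}| .
\]
Integrate in $t$ and sum over $k$. By \eqref{L1} and \eqref{basic}, the last term contributes at most $C_T\sqrt h$. By \eqref{var}, the first term contributes in the limit at most $C\int_0^{T+1}\!\int|P-\bar P|^2\dd\mu$, which can be made arbitrarily small. Hence $\sum_khR^{d-1}n_k\to0$.

The $2R$-neighborhood $U_k'$ of $U_k$ is covered by $C\eps^{-d}n_k$ balls of radius $R$. So \eqref{dens} gives
\[
\sum_kh\big(\mu_{u_k}(U_k')+\mu_{u_{k-1}}(U_k')\big)\to0 .
\]
Finally, \eqref{tube} with $\ell=Lh$ and \eqref{basic} give $\limsup_h\sum_k\beta_k\le C/L$ for every $L>0$.
\end{proof}

\subsection{The discrete local energy inequality}

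\begin{proposition}\label{key}
Let $\eps$ be small and $k\ge2$. Let $\phi\in C^2(\T)$ be positive, and assume that $h\le\eps^2$ and $\sqrt h\,\|\nabla\log\phi\|_\infty\le1$. Then
\begin{align}
\mu_u(\phi)-\mu_\bu(\phi)&\le h\int\zeta_k^2\,(\nabla\phi-\phi H_k)\cdot v_k\dd\mu_u\notag\\
&\quad+C\|\phi\|_{C^2}\,\eps ha_k^2+C\big(\|\nabla\phi\|_\infty+\iota a_k\|\phi\|_\infty\big)\beta_k,\label{loc}\\
E[u]-E[\bu]&\le-h\int\zeta_k^2|v_k|^2\dd\mu_u+C\eps ha_k^2+Ca_k\beta_k .\label{glob}
\end{align}
\end{proposition}

\begin{proof}
We drop the index $k$.

\emph{Step 1: normal coordinates.} All points of $\Gamma:=\{x\in\Sigma_u:\dist(x,Z)>R/(2\eps)\}$ are $\eps$-regular. So $\Gamma$ is a $C^2$ hypersurface, which we orient by letting $\nu$ point towards the larger label. The tensor $A:=\nabla_\Gamma\nu$ satisfies $|A|\le C\eps/R$, and $H=-(\operatorname{tr}A)\nu$ on $\Gamma$.

The map $(x,s)\mapsto x+s\nu(x)$ is a $C^1$ diffeomorphism from $\Gamma\times(-r/4,r/4)$ onto an open set $\mathcal N$. Indeed, it is a local diffeomorphism. If $(x,s)$ and $(x',s')$ have the same image, then $x'$ lies on the graph that describes $\Sigma_u$ in $B_r(x)$, and
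\[
|x-x'|^2=(x-x')\cdot\big(s'\nu(x')-s\nu(x)\big)\le C\eps|x-x'|^2 .
\]
This forces $x=x'$.

In these coordinates $u$ equals $u^-(x)$ for $s<0$ and $u^+(x)$ for $s>0$. Likewise, $\bu$ equals $u^-(x)$ for $s<g(x)$ and $u^+(x)$ for $s>g(x)$, where $g\in C^1(\Gamma)$ and $|g|\le C\eps R$. In $B_r(x)$ the set $\Sigma_\bu$ is an $\eps$-Lipschitz graph, and $\nu(x)$ is $C\eps$-close to its vertical direction. Therefore $\rho\le|g|\le(1+C\eps)\rho$ on $\Gamma$. For both choices \eqref{A} and \eqref{B}, the definition \eqref{vk} gives $hv=-\operatorname{sign}(g)\rho\,\nu$ on $\Gamma$. Thus
\begin{equation}\label{gv}
|hv+g\nu|\le C\eps h|v|,\qquad|g|\le Ch|v| .
\end{equation}

\emph{Step 2: the intermediate partition.} Let $\eta:=1-\zeta^2$. Define $w:=\bu$ outside $\mathcal N$. In $\mathcal N$, let $w:=u^-(x)$ for $s<\eta(x)g(x)$ and $w:=u^+(x)$ for $s>\eta(x)g(x)$. Since $\Sigma_u\cap\spt\zeta$ is a compact subset of $\Gamma$, the map $w$ is a partition that differs from $\bu$ only in a compact subset of $\mathcal N$. Clearly $w\in\{u,\bu\}$ almost everywhere.

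We claim that $w=u$ a.e.\ outside $U$. It suffices to consider $y\notin U\cup\Sigma_u\cup\Sigma_\bu$ with $u(y)\ne\bu(y)$ and, by \eqref{Linf}, $\rho(y)\le CR$. Let $x$ be a point of $\Sigma_u\cup\Sigma_\bu$ nearest to $y$. For small $\eps$ we have $x\notin Z$. The ball $B_{|x-y|}(y)$ lies in $\{u\ne\bu\}$, whereas $\{u\ne\bu\}\cap B_r(x)$ lies between two graphs of height at most $\eps r$. Hence $|x-y|<r/4$, and $y$ lies between these graphs. A point $x'$ of $\Sigma_u$ nearest to $y$ then satisfies $|x'-y|\le2\eps r$. So $x'\in\Gamma$, $\zeta(x')=1$, and $y\in\mathcal N$ lies on the normal through $x'$. This gives $w(y)=u(y)$.

Thus $|\{w\ne u\}|\le\beta$, and Lemma \ref{paste} yields
\begin{equation}\label{half1}
\mu_u(\phi)-\mu_w(\phi)\le C\big(\|\nabla\phi\|_\infty+\iota a\|\phi\|_\infty\big)\beta .
\end{equation}

\emph{Step 3: comparison of $w$ with $\bu$.} For fixed $x\in\Gamma$, $|s|\le|g(x)|$ and $p\in T_x\Gamma$, set
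\[
b(s):=\phi(x+s\nu)\det(\Id+sA),\qquad Q(s,p):=b(s)\Big(\sqrt{1+|(\Id+sA)^{-1}p|^2}-1\Big).
\]
The area formula for normal graphs gives
\[
\mu_w(\phi)-\mu_\bu(\phi)=\int_\Gamma\Big(b(\eta g)-b(g)+Q\big(\eta g,\nabla(\eta g)\big)-Q(g,\nabla g)\Big)\dd\mu_u,
\]
where gradients are tangential.

The function $Q(s,\cdot)$ is convex, and $0\le Q(s,p)\le C\|\phi\|_\infty|p|^2$. For $p\ne0$ we have $|\partial_s\log Q|\le C|A|+\|\nabla\log\phi\|_\infty$, because the logarithmic derivative of $z\mapsto\sqrt{1+z}-1$ is at most $1/z$. Hence $|g|\,|\partial_s\log Q|\le C\eps\le1$, and so $Q(\eta g,p)\le e^{1-\eta}Q(g,p)$. Where $\zeta>0$, we write
\[
\nabla(\eta g)=\eta\nabla g+(1-\eta)\Big(-\frac{2g\nabla\zeta}\zeta\Big).
\]
Convexity and the inequality $\eta e^{1-\eta}\le1$ then give
\begin{align*}
Q\big(\eta g,\nabla(\eta g)\big)&\le e^{1-\eta}\big(\eta\,Q(g,\nabla g)+C\|\phi\|_\infty g^2|\nabla\zeta|^2\big)\\
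&\le Q(g,\nabla g)+C\|\phi\|_\infty\eps^2g^2/h .
\end{align*}
Where $\zeta=0$, the two $Q$-terms agree almost everywhere.

Next, $b'(0)=(\nabla\phi-\phi H)\cdot\nu$, and $|b''|\le C\|\phi\|_{C^2}(1+|A|^2)\le C\|\phi\|_{C^2}\eps^2/h$. Therefore
\[
b(\eta g)-b(g)\le-\zeta^2g\,(\nabla\phi-\phi H)\cdot\nu+C\|\phi\|_{C^2}\eps^2g^2/h .
\]
Using \eqref{gv} and \eqref{L2}, we conclude that
\[
\mu_w(\phi)-\mu_\bu(\phi)\le h\int\zeta^2(\nabla\phi-\phi H)\cdot v\dd\mu_u+C\|\phi\|_{C^2}\,\eps ha^2 .
\]
Adding \eqref{half1} proves \eqref{loc}.

\emph{Step 4: the multipliers.} Let $i\in I$. By \eqref{gv} and \eqref{L2},
\begin{align*}
|\{w=i\}|-|\{\bu=i\}|&=\int_\Gamma\big(\one_{\{u^-=i\}}-\one_{\{u^+=i\}}\big)\int_g^{\eta g}\det(\Id+sA)\dd s\dd\Hd\\
&=-h\int\zeta^2v\cdot\mathrm d\nabla\chi_i+O(\eps ha).
\end{align*}
Since $|\{\bu=i\}|=|\{u=i\}|$, the left-hand side has modulus at most $\beta$. Now \eqref{EL} and $|\lambda_k|\le Ca$ give
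\[
\Big|h\int\zeta^2(H-v)\cdot v\dd\mu_u\Big|\le Ca\beta+C\eps ha^2 .
\]
So \eqref{glob} follows from \eqref{loc} with $\phi=1$.
\end{proof}

\subsection{Validity of the energy inequalities}
Fix $0\le s<t\le T$ and a positive $\phi\in C^2(\T\times[0,T+1])$. Put $\phi_k:=\phi(\cdot,(k-1)h)$. All sums in this subsection run over $\lfloor s/h\rfloor+2\le k\le\lfloor t/h\rfloor+1$.

For $M\in[1,\infty]$ let $z_k:=\zeta_k^2\one_{\{a_k\le M\}}$. By Lemma \ref{few} and \eqref{basic},
\[
\limsup_{h\to0}\sum_kh\,\mu_{u_k}(\{z_k\ne1\})\le C_T/M^2 .
\]
By \eqref{weakconv} and the Cauchy--Schwarz inequality, every continuous field $\xi$ thus satisfies
\begin{equation}\label{cut}
\limsup_{h\to0}\Big|\sum_kh\int z_kv_k\cdot\xi(\cdot,(k-1)h)\dd\mu_{u_k}-\int_s^t\!\!\int_\T v\cdot\xi\dd\mu\Big|\le\frac{C_T\|\xi\|_\infty}M .
\end{equation}
The end points of the time interval cause no error, because $v^h$ is bounded in $L^2(\mu^h)$. Since $z_k|v_k|^2\ge2z_kv_k\cdot\xi-|\xi|^2$, it follows that
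\begin{equation}\label{lsc}
\liminf_{h\to0}\sum_kh\int z_k\phi_k|v_k|^2\dd\mu_{u_k}\ge\int_s^t\!\!\int_\T\phi\,\big(2v\cdot\xi-|\xi|^2\big)\dd\mu-\frac{C_T\|\phi\xi\|_\infty}M .
\end{equation}

\subsubsection{The sharp energy dissipation inequality}
Let $M<\infty$. We use \eqref{glob} for the steps with $a_k\le M$, and $E[u_k]\le E[u_{k-1}]$ for the others. Summing, we get
\[
\mu_t^h(\T)-\mu_s^h(\T)\le-\sum_kh\int z_k|v_k|^2\dd\mu_{u_k}+C_T\eps+CM\sum_k\beta_k .
\]
Let $h\to0$, using Lemma \ref{few} and \eqref{lsc} with $\phi=1$. Then let $\eps\to0$, $M\to\infty$, and finally $\xi\to v$ in $L^2(\mu)$. This proves \eqref{EDI}.

\subsubsection{Brakke's inequality and the $L^2$-flow property}
Now take $M=\infty$. Write
\[
\mu_{u_k}(\phi_k)-\mu_{u_{k-1}}(\phi_{k-1})=\big(\mu_{u_k}(\phi_k)-\mu_{u_{k-1}}(\phi_k)\big)+\mu_{u_{k-1}}(\phi_k-\phi_{k-1}).
\]
The sum of the last terms tends to $\int_s^t\int\partial_\tau\phi\dd\mu$. To the bracket we apply \eqref{loc}, which is allowed for small $h$. Lemma \ref{few} and \eqref{cut} with $\xi=\nabla\phi$ give
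\begin{align}
&\mu_t(\phi(\cdot,t))-\mu_s(\phi(\cdot,s))-\int_s^t\!\!\int_\T(\partial_\tau\phi+\nabla\phi\cdot v)\dd\mu\notag\\
&\qquad\le\limsup_{h\to0}\sum_k\Big(-h\int\zeta_k^2\phi_kH_k\cdot v_k\dd\mu_{u_k}+C\iota\|\phi\|_\infty a_k\beta_k\Big)+C_T\|\phi\|_{C^2}\eps .\label{sum}
\end{align}

If $I=\emptyset$, then $\iota=0$, $H_k=v_k$ and $H=v$. We use \eqref{lsc}, and let $\eps\to0$ and $\xi\to v$. This proves \eqref{Brakke} for positive $C^2$ functions, and the general case follows by approximation in $C^1$.

For any $I$ we have $\beta_k\le Cha_k$ by \eqref{L1}. So, by \eqref{L2} and \eqref{basic}, the left-hand side of \eqref{sum} is at most $C_T\|\phi\|_\infty$. Given a nonzero $\psi\in C_c^2(\T\times(0,T))$, we apply this to $\phi=2\|\psi\|_\infty\pm\psi$, with $s=0$ and $t=T$. Since $\mu_\tau(\T)\le E_*$, we obtain \eqref{L2flow}, first for such $\psi$ and then by approximation for $C^1$ functions.

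\subsection{Transport of the phases}
Let $\psi\in C_c^1(\T\times(0,T))$ and $\psi_k:=\psi(\cdot,(k-1)h)$. Apply \eqref{tube} with $\ell=Lh$ to the superlevel sets of $|\psi_k|$ and integrate over the levels. This gives
\[
\int_{\{u_k\ne u_{k-1}\}}|\psi_k|\dd x\le CLh\int\sup_{B_{2Lh}(x)}|\psi_k|\dd\mu_{u_{k-1}}(x)+\frac{C\|\psi\|_\infty D_k}{Lh}.
\]
Summing over $k$ and letting $h\to0$, we find for every $L>0$
\[
\Big|\int_0^T\!\!\int_\T\chi_i\,\partial_t\psi\dd x\dd t\Big|\le CL\int|\psi|\dd\mu+\frac CL\|\psi\|_\infty .
\]
So $\partial_t\chi_i$ is a finite measure, and $|\partial_t\chi_i|(O)\le CL\mu(O)+C/L$ for open sets $O$. Hence $|\partial_t\chi_i|\ll\mu$. Since also $\nabla\chi_i=q_i\mu$, the full space-time gradient of $\chi_i$ is absolutely continuous with respect to $\mu$.

By \eqref{L2flow}, the space-time divergence of $(v,1)\mu$ is a Radon measure. Lemma \ref{tangent} now gives $\partial_t\chi_i+v\cdot\nabla\chi_i=0$. As $u$ is continuous in time with values in $L^1$, this is \eqref{transport}. The proof of Theorem \ref{main} is complete.\qed

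\subsection{Proof of Corollary \ref{DG}}\label{secDG}
Write $\chi=\chi_1$ and $q=q_1$. The definition in \cite{LP} asks for oriented varifolds $\hat\mu_t$, with weights $\mu_t$ of measurable total mass, such that $\int p\cdot\xi\dd\hat\mu_t(x,p)=\int\xi\cdot\mathrm d\nabla\chi(t)$ for all fields $\xi$. It also asks for $V\in L^2(\mu)$ with $\partial_t\chi=-V\mu$ and $\chi(0)=\one_{\{u_0=1\}}$, such that
\begin{equation}\label{DGI}
\mu_t(\T)+\frac12\int_s^t\!\!\int_\T V^2\dd\mu+\sup_B\int_s^t\!\!\int_\T\Big(P:\nabla B-\frac12|B|^2\Big)\dd\mu\le\mu_s(\T).
\end{equation}
The supremum is over $C^1$ fields with compact support in time. In the volume preserving case they must satisfy $\int\chi\Div B\dd x=0$ at each time.

Let $n$ be a unit normal to the varifold. We have $|q|\le1$, and $q$ is parallel to $n$ by the locality of approximate tangent planes. Set
\[
\hat\mu_t:=\mu_t\otimes\Big(\frac{1+q\cdot n}2\,\delta_n+\frac{1-q\cdot n}2\,\delta_{-n}\Big),\qquad V:=v\cdot q .
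\]
The compatibility condition holds by construction, and $\partial_t\chi=-V\mu$ is \eqref{transport}. Clearly $|V|\le|v|$. For admissible $B$, \eqref{law} gives $\int P:\nabla B\dd\mu_\tau=-\int v\cdot B\dd\mu_\tau$. So the supremum in \eqref{DGI} is at most $\frac12\int_s^t\int|v|^2\dd\mu$, and \eqref{DGI} follows from \eqref{EDI}. Finally, $G=\{1,2,\dots\}$, so the varifolds are integral.\qed

\appendix
\section{Compactness of varifolds with quantized multiplicity}
For integer multiplicities the next lemma is Allard's compactness theorem \cite{All}. For general $G$ we follow the projection argument of Allard's strong constancy lemma \cite{All2}; see also \cite{DR}.

\begin{lemma}\label{quant}
Let $V_n$ be rectifiable $(d-1)$-varifolds on $\T$ with multiplicities in $G$, and with uniformly bounded masses and total first variations. If $V_n\to V$, then $V$ is rectifiable with multiplicity in $G$.
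\end{lemma}

\begin{proof}
The multiplicities are bounded below by $\min G>0$. So $V$ is rectifiable by Allard's compactness theorem for rectifiable varifolds \cite[Theorem 42.7]{Simon}. Let $\omega$ be a weak* limit point of $\|\delta V_n\|$. At $\|V\|$-a.e.\ $x$ there is a tangent plane, say $\{y_d=0\}$, with multiplicity $\theta>0$, and $\omega(\bar B_r(x))=O(r^{d-1})$. A diagonal argument gives rescalings $W_n$ of a subsequence of the $V_n$ that converge to $\theta$ times this plane, with locally bounded first variations.

Let $\theta_n$, $\nu_n$, $P_n$ be the multiplicity, normal and tangent projection of $W_n$. Fix a nonnegative $\psi\in C_c^\infty(\R^d)$ with $\psi=1$ on $[-1,1]^d$, and set $\Theta_n(y'):=\sum_{y_d}(\psi\theta_n)(y',y_d)$. By the area formula, $\Theta_n\dd y'$ is the projection of $\psi\,|\nu_n\cdot e_d|\,\|W_n\|$. Hence $\Theta_n\to\theta\psi(\cdot,0)$ in distributions. For $j<d$ and $\varphi=\varphi(y')$,
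\begin{align*}
\int\Theta_n\partial_j\varphi\dd y'&=\int\psi\,\big(|\nu_n\cdot e_d|\,e_j-P_ne_j\big)\cdot\nabla\varphi\dd\|W_n\|\\
&\quad+\delta W_n(\psi\varphi e_j)-\int\varphi\,P_n\nabla\psi\cdot e_j\dd\|W_n\| .
\end{align*}
Thus $\nabla\Theta_n=\Div X_n+b_n$. Here $X_n$ and $b_n$ are measures supported in a fixed compact set, the total variation of $X_n$ tends to zero, and that of $b_n$ is bounded.

Mollify this identity at a scale so small that $\Theta_n$ changes by at most $1/n$ in $L^1$. If $\mathcal K$ is the gradient of the fundamental solution of the Laplacian in $\R^{d-1}$, the mollified functions satisfy $\Theta_n=\mathcal K*\Div X_n+\mathcal K*b_n$. The first term tends to zero in distributions, and also in measure by the weak $(1,1)$ estimate of Calder\'on and Zygmund. The second term is precompact in $L^1_{loc}$, because $\mathcal K\in L^1_{loc}$. It therefore converges to $\theta\psi(\cdot,0)$ in $L^1_{loc}$.

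So the original functions $\Theta_n$ converge to $\theta$ in measure on $(-1,1)^{d-1}$. On this cube, $\Theta_n\in G\cup\{0\}$ outside a set of measure at most $C\|W_n\|(\spt\psi\cap\{|y_d|\ge1\})$, which tends to zero. Since $G\cup\{0\}$ is closed, $\theta\in G$.
\end{proof}

\section{A lemma on the velocity of a phase boundary}
The blow-up argument below goes back to Mugnai and R\"oger \cite{MR}; see \cite{ST,Tas} for its use in identifying the velocity of the phases.

\begin{lemma}\label{tangent}
Let $\mu$ be a Radon measure on an open set $O\subset\R^{d+1}$, and let $b\in L^1_{loc}(\mu;\R^{d+1})$ be such that $\omega:=\Div(b\mu)$ is a Radon measure. If $\chi\in BV_{loc}(O;\{0,1\})$ and $|\nabla\chi|\ll\mu$, then $b\cdot\nabla\chi=0$.
\end{lemma}

\begin{proof}
Let $m:=|\nabla\chi|$, and write $\mu=\theta m+\mu^s$ with $\mu^s\perp m$. Since $m\ll\mu$, we have $\theta>0$ $m$-a.e. We use De Giorgi's structure theorem and the differentiation theorem of Besicovitch. For $m$-a.e.\ $z$, the blow-ups of $m$ converge to $\mathcal H^d\llcorner n(z)^\perp$, where $n$ is the normal of the reduced boundary. Moreover, $z$ is a Lebesgue point of $\theta b$ with respect to $m$, and
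\[
|b\mu^s|(B_r(z))=o(r^d),\qquad|\omega|(B_r(z))=O(r^d).
\]
Test $\Div(b\mu)=\omega$ with $r^{1-d}\psi((\cdot-z)/r)$, where $\psi\in C_c^1(\R^{d+1})$, and let $r\to0$. We obtain
\[
\theta(z)\int_{n(z)^\perp}b(z)\cdot\nabla\psi\dd\mathcal H^d=0 .
\]
As $\psi$ is arbitrary, $b(z)\cdot n(z)=0$.
\end{proof}

\end{document}
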